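# The 't Hooft expansion for convex multi-matrix models and for two-dimensional matrix $\Phi^4$ theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the genus expansion of multi-trace correlators, to all orders in $1/N^2$, for two classes of interacting matrix theories. The first consists of all multi-matrix models with a uniformly convex polynomial potential, with no smallness assumption. The second is the renormalized Hermitian matrix $\Phi^4$ field theory on $\mathbb R^2$, at small 't Hooft coupling independent of $N$. Both results come from an all-order expansion of the random matrix itself around a master field.

## 1. Results

Gwilliam, Hamilton and Zeinalian [1] compute multi-trace GUE correlators by cutting and joining cyclic words. For interacting theories, the same combinatorics gives 't Hooft's formal sums over ribbon graphs [2]. The analytic problem is whether these sums describe the actual measure. Write $\operatorname{tr}=N^{-1}\operatorname{Tr}$, and let $\kappa_m$ denote the joint cumulant.

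**Matrix models.** Call a self-adjoint polynomial $V\in\mathbb C\langle x_1,\dots,x_d\rangle$ *uniformly convex* if, for some $c>0$, the function $\operatorname{Tr}V(X)-\frac c2\sum\operatorname{Tr}X_i^2$ is convex on Hermitian tuples of every size. Put $V_0=\frac12\sum x_i^2$ and $V_\lambda=(1-\lambda)V_0+\lambda V$. The model is
$$Z_{N,\lambda}^{-1}e^{-N\operatorname{Tr}V_\lambda(X)}dX,\qquad 0\le\lambda\le1 .$$
Its interaction is $\Phi=N\operatorname{Tr}(V-V_0)$.

**Field theory.** Let $\Lambda=\varepsilon\mathbb Z^2/L\mathbb Z^2$, where $\varepsilon\le1\le L$ and $L/\varepsilon\in\mathbb N$. Write $\int=\varepsilon^2\sum$, and let $\nabla,\Delta$ be the lattice gradient and Laplacian. The measure on Hermitian matrix fields is proportional to
$$\exp\Big(-\frac N2\int_\Lambda\operatorname{Tr}\big(|\nabla X|^2+X^2\big)-\lambda\Phi\Big)dX,\qquad \Phi=\frac N4\int_\Lambda :\!\operatorname{Tr}X^4\!:\,.$$
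Up to a constant, $:\!\operatorname{Tr}X^4\!:\;=\operatorname{Tr}X^4-4\gamma\operatorname{Tr}X^2-2\gamma N^{-1}(\operatorname{Tr}X)^2$. Here $\gamma=(1-\Delta)^{-1}(0,0)$ diverges as $\varepsilon\to0$. Extend $X$ periodically and put $X(\varphi)=\int_{\varepsilon\mathbb Z^2}\varphi X$ for $\varphi\in C_c^\infty(\mathbb R^2)$.

**The expansion.** Let $P_1,\dots,P_m$ be polynomials in the $X_i$, or in finitely many $X(\varphi)$. At $\lambda=0$, Wick's theorem gives
$$\kappa_{m+n}(\operatorname{Tr}P_1,\dots,\operatorname{Tr}P_m,\Phi,\dots,\Phi)=\sum_{g\ge0}N^{2-m-2g}A_{g,n},$$
where $A_{g,n}$ is a finite sum over connected ribbon graphs of genus $g$. The *genus-$g$ series* is $\sum_n(-\lambda)^nA_{g,n}/n!$. The expansion we seek is
$$\kappa_m(\operatorname{Tr}P_1,\dots,\operatorname{Tr}P_m)=N^{2-m}\Big(\sum_{g=0}^{k-1}\frac{a_g(\lambda)}{N^{2g}}+O(N^{-2k})\Big)\quad\text{for every }k. \tag{1}$$

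**Theorem A.** Let $V$ be uniformly convex.

1. Expansion (1) holds uniformly for $\lambda\in[0,1]$.
2. The $a_g$ are holomorphic on a connected neighbourhood $\Omega$ of $[0,1]$ that depends only on $V$. Their Taylor series at $0$ are the genus-$g$ series.
3. The free energy $N^{-2}\log(Z_{N,\lambda}/Z_{N,0})$ has an all-order expansion in $N^{-2}$ with coefficients analytic in $\lambda$.
4. For each $\lambda\in[0,1]$ the tuple $X$ converges strongly. That is, normalized traces and operator norms of polynomials in $X$ converge in probability to those of a tuple in a tracial von Neumann algebra.

**Theorem B.** There is an absolute constant $\lambda_0>0$ with the following properties in the field theory.

1. Every genus-$g$ series converges on $\Omega=\{|\lambda|<2\lambda_0\}$.
2. Expansion (1) holds with $a_g$ equal to these sums, uniformly in $\lambda\in[0,\lambda_0]$, in $\varepsilon$ and in $L$.
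3. For large fixed $N$, the joint laws of smeared fields are tight as $\varepsilon\to0$ and $L\to\infty$. Any choice of limit points satisfies (1), with $a_g$ the convergent sum of the continuum Feynman amplitudes of genus $g$.

### Previous work

For one matrix, the expansion is known throughout the off-critical one-cut regime [3]. For general multi-matrix interactions, all-order expansions were known for small perturbations of the Gaussian, by Guionnet and Maurel-Segala [4], Maurel-Segala [5], and Parraud and Schnelli [6]. The leading order is known under convexity hypotheses [7, 8]. Guionnet and Shlyakhtenko [7] also obtain analyticity and strong convergence under an operator form of convexity.

Most recently, Jekel, Nikitopoulos and Parraud [9] reach order $k$ for smooth, not necessarily polynomial, perturbations whose second derivatives are $O(1/k)$. They describe a condition independent of $k$ as out of reach of their method. For polynomial potentials, Theorem A needs no upper bound on the interaction.

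In field theory, rigorous large-$N$ results cover vector models [10–12], the exactly solvable two-dimensional Yang–Mills theory [13], and strongly coupled lattice gauge theory [14]. Chandra, Hairer and Peev [15] solve the $N=\infty$ dynamical $\Phi^4$ equation locally in time, in three dimensions. To my knowledge, even the existence of the large-$N$ limit of the matrix $\Phi^4_2$ measure is new.

I do not treat general nonconvex potentials, for which the existence of the limit remains open [16], or the field theory at large coupling.

### Method

We solve the Langevin equation as a formal series in $1/N$, in a completion of the algebra of words and cyclic words. Exact Wick ordering at finite $N$ removes self-contractions, so Hilbert space norms control every nonplanar term. A stability estimate then compares the truncated series with the true solution.

Stochastic master fields go back to Greensite and Halpern [17]. A weighted chaos algebra at $N=\infty$ appears in [15]. Section 5 uses the decomposition of Da Prato and Debussche [18] and weighted energy estimates in the style of Mourrat and Weber [19].

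## 2. A Wick calculus uniform in $N$

For a matrix, put $|A|_p=(\operatorname{tr}|A|^p)^{1/p}$, and let $|A|_\infty$ be the operator norm. Thus $|A|_\infty\le N^{1/p}|A|_p$. For a random matrix, put $\|A\|_{L^p}=(\mathbb E|A|_p^p)^{1/p}$.

Let $H$ be a separable real Hilbert space. Let $W(h)$, $h\in H$, be centred jointly Gaussian Hermitian matrices with
$$\mathbb E\,W(h)_{ij}W(h')_{kl}=N^{-1}\langle h,h'\rangle\delta_{il}\delta_{jk}.$$
No constant in this section depends on $H$.

### 2.1 Diagrams

A *shape* $\mathbf n=(n_0;n_1,\dots,n_r)$ consists of a *word* of length $n_0\ge0$ and $r\ge 0$ *traces* of lengths $1\le n_1\le\dots\le n_r$. Its degree is $|\mathbf n|=\sum n_i$.

A *kernel* of this shape is a tensor $a\in H_{\mathbb C}^{\otimes|\mathbf n|}$ that is invariant under rotating each trace and under permuting traces of equal length. Its tensor slots are its *legs*, and $\|a\|$ is its Hilbert norm. Define $I$ by linearity and continuity from
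$$I(h_1\otimes h_2\otimes\cdots)=\;:\!W(h_1)\cdots W(h_{n_0})\operatorname{Tr}\big(W(h_{n_0+1})\cdots W(h_{n_0+n_1})\big)\cdots\!:$$
where the colons denote the entrywise Wick product. Averaging a tensor over the symmetries preserves $I$ and does not increase the norm. We have $I(a)^*=I(a^*)$, where $*$ conjugates and reverses the word and each trace.

The diagram formula for Wick products [20, Ch. 3] reads
$$I(a_1)\cdots I(a_q)=\sum_\pi N^{-e(\pi)}I\big(\pi(a_1,\dots,a_q)\big). \tag{2}$$
Here $\pi$ runs over partial matchings of the legs with no pair inside one factor. The kernel $\pi(a_1,\dots,a_q)$ is obtained by contracting the paired legs and symmetrizing. If $\pi$ has $k$ pairs and creates $\ell$ free index loops, then $e(\pi)=k-\ell$. Since there are no self-contractions, Cauchy–Schwarz gives
$$\|\pi(a_1,\dots,a_q)\|\le\prod\|a_i\|. \tag{3}$$

**Lemma 1.** Suppose the factors have total degree $D$ and $r$ traces in total.

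(a) We have $e(\pi)\ge0$. At most $(1+D)^{9e+9q+3r}$ matchings have $e(\pi)=e$.

(b) The output of such a matching has at most $r+6e+6q$ traces, and their number is congruent to $r+e$ modulo $2$.

(c) Let $q=2$, and suppose one factor has no traces. Then $e(\pi)=0$ exactly when, for some $j\ge0$, $\pi$ pairs the last $j$ legs of the first word with the first $j$ legs of the second in reverse order.

*Proof.* Each pair has two *sides*, one for each index identification. The length of a loop is its number of sides. Call a loop *inner* if it avoids the junctions between words of different factors. There are at most $q-1$ junctions. An inner loop has length at least $2$, because no factor is paired with itself.

Let $b$ be the number of inner loops of length $2$. Counting sides gives $2b+3(\ell-b-q)\le2k$, so
$$k-b\le3e+3q.$$

An inner loop of length $2$ links two pairs $\{u,v\}$ and $\{u^+,v^-\}$, where $\pm$ denote the next and previous leg in a word or trace. These links organize the pairs into $k-b$ paths and some cycles. A cycle exhausts a trace in each of two different factors, so there are at most $r$ cycles. Each path or cycle is determined by two legs and its length. This gives the count in (a).

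An output trace is either an untouched input trace or uses one of the $2(k-b)$ sides outside these loops. This gives the bound in (b). For the parity, contract the pairs one at a time. Each contraction cuts or joins, changing the number of traces, empty ones included, by $\pm1$.

Let $q=2$. Inner loops then have even length, and a loop through the junction has odd length. Hence $2\ell-1\le2k$, so $e\ge0$. The case of general $q$ follows by multiplying factors successively, since exponents add.

Finally, in the setting of (c), suppose $\ell=k\ge1$. There are no cycles, so $b<k$. The side count then forces one junction loop of length $1$ and $k-1$ inner loops of length $2$. The pairs therefore form a single path starting at the junction. The converse is immediate. ∎

### 2.2 Symbols

A *weight* is a function $w(n)=(1+n)(1+n/R)^\sigma$ with $\sigma\in\mathbb N$ and $R\ge\max(\sigma,1)$. Put $w_0(n)=1+n$. Weights satisfy $w(n+n')\le w(n)w(n')$ and $w(1)\le6$.

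A *symbol* is a family of kernels $a=(a_{\mathbf n})$, with a bounded number of traces, such that
$$\|a\|_w=\sum_{\mathbf n}w(|\mathbf n|)\|a_{\mathbf n}\|<\infty\quad\text{for every weight }w.$$
For fixed $\sigma$ these norms are equivalent, and $\|a\|_w\to\|a\|_{w_0}$ as $R\to\infty$.

Put $\mu_e=\sum_{e(\pi)=e}\pi$. By Lemma 1 and (3), each $\mu_e$ is a continuous multilinear operation on symbols with a given bound on the number of traces.

Suppose at most one factor has traces. By Lemma 1(c), $\mu_0$ then acts on the words and leaves the traces untouched. Iterating the identity $\sum_{j=0}^{\min(n,n')}(1+n+n'-2j)=(1+n)(1+n')$ gives, in this case,
$$\sum_{e(\pi)=0}w\big(\deg\pi(a_1,\dots,a_q)\big)\le\prod_i w(\deg a_i). \tag{4}$$

Thus the symbols without traces form a $*$-algebra $\mathcal A=\mathcal A(H)$ under $ab=\mu_0(a,b)$, and every $\|\cdot\|_w$ is submultiplicative on it. This product is the product formula for free Wick polynomials. So $\mathcal A$ is a subalgebra of the tracial von Neumann algebra $(\Gamma(H),\tau)$ generated by the semicircular elements $s(h)$, and $L^2(\Gamma(H))$ is the full Fock space. We write $\|\cdot\|$ also for the Fock space norm. The Haagerup–Bożejko inequality [21, 22] states that $\|a\|_{\rm op}\le\|a\|_{w_0}$.

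### 2.3 Estimates at finite $N$

**Lemma 2.** Let $a$ be a kernel of degree $n$ with $r$ traces. If $p$ is even and $N\ge2(1+pn)^9$, then
$$\|I(a)\|_{L^p}\le2(1+pn)^{9+3r}\|a\|.$$

*Proof.* Expand $\mathbb E\operatorname{tr}(I(a)I(a)^*)^{p/2}$ by (2). Only complete matchings contribute. By (3) and Lemma 1, their sum is at most $\|a\|^p\sum_eN^{-e}(1+pn)^{9e+9p+3pr}$. ∎

Realize a symbol as the random matrix
$$J(a)=\sum_{|\mathbf n|\le N^{1/100}}I(a_{\mathbf n}).$$

**Proposition 3.** Fix $q$, $K$ and a bound on the number of traces. There are $C$, $w$ and $N_0$ such that, for $N\ge N_0$ and even $p\le N^{1/100}$, we have $\|J(a)\|_{L^p}\le Cp^C\|a\|_w$ and
$$\Big\|J(a_1)\cdots J(a_q)-\sum_{e<K}N^{-e}J\big(\mu_e(a_1,\dots,a_q)\big)\Big\|_{L^p}\le Cp^CN^{-K}\prod\|a_i\|_w .$$

*Proof.* The first bound follows from Lemma 2. For the second, fix the shapes of the factors, with total degree $D\le qN^{1/100}$. By Lemmas 1 and 2, the terms of (2) with exponent $e$ have total $L^p$ norm at most
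$$2N^{-e}(1+pD)^{27e+27q+6r+9}\prod\|a_{i,\mathbf n_i}\|.$$
For large $N$ we have $(1+pD)^{27}\le N/2$. The sum over $e\ge K$ is therefore geometric. Its sum over shapes has the required bound once $\sigma$ is large.

For $e<K$, the two sides differ only through the truncation in $J$. Every term in the difference has total input degree $D>N^{1/100}$ and output degree at most $qN^{1/100}$. Lemma 2 applies to it, and increasing $\sigma$ by $100K$ supplies the factor $N^{-K}$. ∎

We also need a bound with no loss in $p$.

**Lemma 4.** For $a\in\mathcal A$, $N\ge N_0$ and even $p\le N^{1/100}$, we have $\|J(a)\|_{L^p}\le3\|a\|_{w_0}$.

*Proof.* Let $G=W(h)$ with $\|h\|=1$. In the expansion used for Lemma 2, every contraction equals $1$ when the kernel is $h^{\otimes n}$. So (3) gives
$$\|I(a_n)\|_{L^p}\le\|a_n\|\,\|\!:\!G^n\!:\!\|_{L^p}.$$
By (2),
$$G:\!G^n\!:\;=\;:\!G^{n+1}\!:+:\!G^{n-1}\!:+\,E_n,\qquad E_n=\frac1N\sum_{j=1}^{n-1}:\!G^{n-1-j}\operatorname{Tr}G^j\!:\,.$$
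For $n\le N^{1/100}$, Lemma 2 gives $\|E_n\|_{L^{2p}}\le N^{-1/2}$. Solving the recurrence yields
$$:\!G^n\!:\;=U_n(G)-\sum_{j<n}U_{n-1-j}(G)E_j,$$
where $U_n$ are the Chebyshev polynomials of the second kind for $[-2,2]$. They satisfy $|U_n(x)|\le(n+1)\exp\big(n\sqrt{(|x|-2)_+}\big)$.

The tail bound $\mathbb P(|G|_\infty>2+u)\le2Ne^{-Nu^2/2}$ from [23] now gives $\|U_n(G)\|_{L^{2p}}\le2(n+1)$ for large $N$, since $pn\le N^{1/50}$. Hölder's inequality gives $\|\!:\!G^n\!:\!\|_{L^p}\le3(n+1)$. ∎

## 3. Expansion around the master field

Say that random matrices $A_N$ *have an expansion* if there are symbols $a_j$ such that, for all fixed $K$ and $p$,
$$\Big\|A_N-\sum_{j<K}N^{-j}J(a_j)\Big\|_{L^p}=O(N^{-K}),$$
and the number of traces in each kernel of $a_j$ is congruent to $j$ modulo $2$.

**Theorem C.** In the setting of Theorem A or B, $X$ can be coupled with $W$ so that each $X_i$, respectively each $X(\varphi)$, has an expansion with leading symbol in $\mathcal A$. The symbols are holomorphic in $\lambda\in\Omega$ and locally bounded in every norm. The error bounds are uniform in the stated real range of $\lambda$. In the field theory, all bounds are uniform in $\varepsilon$ and $L$.

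### 3.1 Theorem C implies Theorems A and B

By Proposition 3, Hölder's inequality and Lemma 1(b), having an expansion is preserved by sums and products. It is also preserved by $A\mapsto(\operatorname{tr}A)1$. Indeed, this map fixes $I(a)$ if the word is empty. Otherwise it closes the word into a new trace and supplies a factor $N^{-1}$.

The expectation of $J(a)$ is the coefficient of the empty shape, which has no traces. Hence every polynomial in normalized traces has an expectation with an expansion in even powers of $1/N$. This gives (1) with holomorphic coefficients, except that finitely many terms with $g<0$ might occur.

Fix the lattice, if there is one. Then $\Phi/N^2$ is, up to a constant, a polynomial in normalized traces. So every derivative
$$\partial_\lambda^n\kappa_m=(-1)^n\kappa_{m+n}(\operatorname{Tr}P_1,\dots,\operatorname{Tr}P_m,\Phi,\dots,\Phi)$$
also has an expansion uniform in $\lambda$. Integrating in $\lambda$ shows that its coefficients are the derivatives of the $a_g$. Thus $a_g^{(n)}(0)=(-1)^nA_{g,n}$ for $g\ge0$. For $g<0$ all derivatives vanish at $0$, so $a_g\equiv0$.

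This proves parts 1 and 2 of both theorems. Part 3 of Theorem A follows by integrating $\partial_\lambda\log Z_{N,\lambda}=-\mathbb E\Phi$.

For strong convergence, let $x\in\mathcal A^d$ be the leading symbol of $X$. Then $P(X)$ has leading symbol $P(x)$. So $\operatorname{tr}P(X)\to\tau(P(x))$ and $|P(X)-J(P(x))|_\infty\to0$ in probability. Approximate $P(x)$ in $\|\cdot\|_{w_0}$ by a polynomial $b$ in finitely many $s(h_i)$, with the $h_i$ orthonormal. Lemma 4 with $p\asymp\log N$ controls $|J(P(x)-b)|_\infty$. Proposition 3 shows that $J(b)$ is asymptotic in operator norm to the same polynomial in the $W(h_i)$. That polynomial has norm tending to $\|b\|_{\rm op}$ by the Haagerup–Thorbjørnsen theorem [24].

It remains to prove part 3 of Theorem B. The uniform moment bounds give tightness, and convergence of the cumulants along convergent subsequences. Each $A_{g,n}$ is a finite sum of connected amplitudes with no self-contraction at an interaction vertex. The lattice propagators converge off the origin. They obey the standard uniform bound $C(1+\log_+|x|^{-1})e^{-|x|/C}$, where $|x|$ is distance on the torus. The amplitudes therefore converge to their continuum values. By Vitali's theorem the $a_g$ converge on $\Omega$, and the uniform estimate (1) passes to the limit. ∎

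### 3.2 The common scheme

In the matrix model put $\omega=1$ and $F=\nabla V_\lambda-\mathrm{id}$, where $\nabla V_\lambda$ is the cyclic gradient. In the field theory put $\omega=(1-\Delta)^{1/2}$ and
$$F(X)=\lambda\big(X^3-2\gamma X-\gamma\operatorname{tr}X\big).$$
Let $X(t)$, $t\in\mathbb R$, be the stationary Langevin diffusion
$$dX=-\big(\omega^2X+F(X)\big)dt+\sqrt2\,dB.$$
It is finite-dimensional, its marginal law is the measure under study, and it has all moments. Define $W(h)=\int h\,dB$, with $H=L^2(\mathbb R)^d$ or $H=L^2(\mathbb R\times\Lambda)$.

Translations $\theta$ of time and space act unitarily on kernels, shifting all legs together. Through them, $\nabla$, $\Delta$ and $\omega$ also act on kernels. Each symbol $a$ gives a stationary process $J(\theta a)$.

Let $Z=W(\theta z)$ be the stationary solution with $F=0$, and put
$$\mathcal K=\int_0^\infty e^{-u\omega^2}\theta_{-u}\,du,\qquad\text{so that}\quad(\partial_t+\omega^2)\theta_t\mathcal Ka=\theta_ta.$$
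We seek symbols satisfying
$$y_j=-\mathcal Kf_j, \tag{5}$$
where $f_j$ is the coefficient of $N^{-j}$ when $F(z+\sum N^{-i}y_i)$ is expanded by (2).

For $j=0$ this is a nonlinear equation for $y_0$, with components in $\mathcal A$. Let $\mathcal L$ be the linearization of $y_0+\mathcal Kf_0$ at the solution. It acts also on symbols with traces and preserves the trace lengths. For $j\ge1$, equation (5) expresses $\mathcal Ly_j$ in terms of $y_0,\dots,y_{j-1}$.

Once $\mathcal L$ is invertible on symbols, all $y_j$ are determined. They have the required parity by Lemma 1(b). For real $\lambda$ they are self-adjoint if $y_0$ is.

Fix $K$ and set
$$Y=\sum_{j<K}N^{-j}J(\theta y_j),\qquad \delta=X-Z-Y,\qquad S=F(Z+Y)-\sum_{j<K}N^{-j}J(\theta f_j).$$
The process $\delta$ is stationary and has all moments. It has an absolutely continuous version satisfying
$$\partial_t\delta=-\omega^2\delta-\big(F(X)-F(X-\delta)\big)-S. \tag{6}$$

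It suffices to show that $|\delta_i|_2$, or $|\delta(\varphi)|_2$, is $O(N^{-K})$ in every $L^p(\mathbb P)$. Indeed $|\cdot|_p\le\sqrt N|\cdot|_2$, so we may apply this with $K+1$ and discard the last term.

## 4. Proof of Theorem C for convex potentials

Assume $c\le1$, so that $c$ is a convexity constant for every $V_\lambda$. Until Step 5 we fix $\lambda$ and write $V$ for $V_\lambda$.

The Hessian $\mathbf H(x)$, the derivative of $\nabla V$ at $x$, is a $d\times d$ matrix of sums of maps $y\mapsto ayb$. For Hermitian matrices it is self-adjoint and at least $c$. Evaluate this inequality on polynomials in GUE matrices, let $N\to\infty$, and use density. For every real Hilbert space $H'$ and every self-adjoint $x\in\mathcal A(H')^d$, we obtain
$$\mathbf H(x)\ge c\quad\text{on }L^2(\Gamma(H'))^d. \tag{7}$$
In particular, $\langle\nabla V(x)-\nabla V(x'),x-x'\rangle\ge c\|x-x'\|^2$ for self-adjoint $x,x'$.

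The main task is to turn this $L^2$ information into rapid decay of the kernels.

**Step 1: the initial value problem.** Put $b_i(t)=s(1_{[0,t]}\otimes e_i)$ and consider
$$x(t)=\sqrt2\,b(t)-\int_0^t\nabla V(x(u))\,du. \tag{8}$$
Picard iteration gives a local self-adjoint solution in each norm $\|\cdot\|_w$. Given $\sigma$ and an initial value in $\mathcal A^d$, choose $R$ large. The existence time then depends only on the $w_0$-norm of that value. So the solution continues in $\mathcal A^d$ as long as $\|x(t)\|_{w_0}$ stays bounded.

**Step 2: bounds uniform in time.** We claim that
$$\sup_t\|x(t)\|_w<\infty\quad\text{for every }w. \tag{9}$$

Let $H_1,H_2,\dots$ be orthogonal copies of $H$. Let $D_i$ replace one leg in $H$ by its copy in $H_i$, summed over legs. On elements with no leg in $H_i$, this agrees with the generator of the rotations mixing $H$ and $H_i$. Rotations are automorphisms, so $D_i$ obeys the Leibniz rule on such elements. For a finite set $\alpha$, put $D_\alpha=\prod_{i\in\alpha}D_i$. For $a\in\mathcal A(H)$,
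$$\|D_\alpha a\|^2=\sum_n n(n-1)\cdots(n-|\alpha|+1)\|a_n\|^2.$$
It therefore suffices to bound every $\|D_\alpha x(t)\|$.

Let $m=\max\alpha$ and $M=\Gamma(H\oplus H_1\oplus\dots\oplus H_{m-1})$. Each $D_\alpha x_i$ lies in the space of tensors with exactly one leg in $H_m$, namely
$$\mathcal E=L^2(M)\otimes H_m\otimes L^2(M).$$
Here $a\,s(h)\,b$ corresponds to $a\otimes h\otimes b$. Left and right multiplications by $M$ generate a $C^*$-algebra $\mathcal T$ on $\mathcal E$. It has the trace $\tau\otimes\tau$, with $2$-norm $|T|_2$. Define
$$\|y\|_\sharp=\sup\{\|Ty\|:T\in\mathcal T,\ |T|_2\le1\}\in[0,\infty].$$
Then
$$\|Ty\|_\sharp\le\|T\|\,\|y\|_\sharp,\qquad\qquad\|y\|_{\rm op}\le2\|y\|_\sharp\quad\text{for symbols }y\in\mathcal E. \tag{10}$$

The first bound holds because $|T'T|_2\le|T'|_2\|T\|$. For the second, write $s(h)=l(h)+l(h)^*$, with $l$ the creation operator. For $a\in M$ and $h,h'\in H_m$, we have $l(h)^*a\,l(h')=\langle h,h'\rangle\tau(a)$. Splitting a finite sum $y=\sum a_ks(h_k)b_k$ into its creation and annihilation parts therefore gives
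$$\|y\|_{\rm op}\le\|E_M(y^*y)\|_{\rm op}^{1/2}+\|E_M(yy^*)\|_{\rm op}^{1/2},$$
where $E_M$ is the conditional expectation. This extends to symbols by continuity. The two terms are the norms of $b\mapsto yb$ and $a\mapsto ay$ on $L^2(M)$, so each is at most $\|y\|_\sharp$.

Let $\mathbf U(t,u)\in M_d(\mathcal T)$ be the propagator of $\dot y=-\mathbf H(x(t))y$. By (7), $\|\mathbf U(t,u)\|\le e^{-c(t-u)}$. Applying $D_m$ to (8) gives
$$D_mx(t)=\sqrt2\int_0^t\mathbf U(t,u)\,db^{(m)}(u),$$
where $b^{(m)}$ is the copy of $b$ in $H_m$. Disjoint time intervals give orthogonal contributions in $\mathcal E$. Hence
$$\|TD_mx_i(t)\|^2=2\sum_j\int_0^t|T\mathbf U_{ij}(t,u)|_2^2\,du\le\frac dc|T|_2^2,$$
and so $\|D_mx_i(t)\|_\sharp\le\sqrt{d/c}$.

Next we bound $x$ itself. Rotate $H$ into $H_1$ through the angle $\pi/2$. By (10), this moves $x_i$ by at most $\pi\sqrt{d/c}$ in operator norm. Taking the conditional expectation onto $\Gamma(H)$ gives
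$$\|x_i-\tau(x_i)\|_{\rm op}\le\pi\sqrt{d/c}.$$
The mean $v=\tau(x)\in\mathbb R^d$ satisfies $\dot v=-\tau(\nabla V(x))$. Monotonicity between $x$ and $x-v$ gives $\frac12\partial_t|v|^2\le-c|v|^2+C|v|$. Thus $\|x_i(t)\|_{\rm op}\le C$.

Finally, let $|\alpha|\ge2$. Then
$$D_\alpha x(t)=-\int_0^t\mathbf U(t,u)g_\alpha(u)\,du.$$
Here $g_\alpha$ is a sum of monomials in the components of $x$ and of the $D_\beta x$, where the sets $\beta$ partition $\alpha$ into at least two blocks. Exactly one block contains $m$. By induction on $|\alpha|$, the corresponding factor has bounded $\sharp$-norm. All other factors lie in $M$ and have bounded operator norm, by induction and (10). So $\|g_\alpha(u)\|_\sharp\le C_{|\alpha|}$. Integrating bounds $\|D_\alpha x(t)\|_\sharp$ uniformly in $t$.

This proves (9). In particular the solution is global.

**Step 3: the master field.** The element $\theta_{-T}x(T)$ is the value at time $0$ of the solution started from $0$ at time $-T$. By monotonicity and (9), two such values with $T'>T$ differ by $O(e^{-cT})$ in $L^2$. By (9) again, they converge in every norm $\|\cdot\|_w$. The limit $x_0\in\mathcal A^d$ satisfies
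$$x_0=z-\mathcal KF(x_0). \tag{11}$$
It is the only self-adjoint solution in $\mathcal A^d$. Indeed, for two solutions, the norm of $\theta_t(x_0-x_0')$ is both constant and exponentially decreasing. Put $y_0=x_0-z$.

**Step 4: inverting $\mathcal L=1+\mathcal KF'(x_0)$.** Fix the trace lengths, and work in the Hilbert direct sum over all word lengths. The Hessian acts only on the word, so (7) still applies. Let $\mathbf U$ now be the propagator for $\mathbf H(\theta_tx_0)$.

The equation $\mathcal Ly=g$ says that $\theta_t(y-g)$ is a bounded solution of
$$\dot v=-\mathbf H(\theta_tx_0)v-\theta_tF'(x_0)g.$$
There is exactly one bounded solution, and it is covariant under time shifts. Therefore
$$\mathcal L^{-1}g=g-\int_{-\infty}^0\mathbf U(0,u)\,\theta_uF'(x_0)g\,du.$$
The norm of this operator is bounded independently of the trace lengths.

Let $\mathcal N$ be the word-length operator. Left or right multiplication by $a_n\in H_{\mathbb C}^{\otimes n}$ is a sum of $n+1$ operators of norm at most $\|a_n\|$, which shift the length by $n,n-2,\dots,-n$. Also $\mathcal K$ commutes with $\mathcal N$. Since $x_0\in\mathcal A^d$, the map $\phi\mapsto e^{i\phi\mathcal N}\mathcal Le^{-i\phi\mathcal N}$ is smooth in operator norm. Hence so is its inverse.

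Taking Fourier coefficients, the block of $\mathcal L^{-1}$ between word lengths $n$ and $n'$ has norm at most $\eta(n-n')$. Here $\eta$ decreases faster than any power and is independent of the trace lengths. Consequently
$$\|\mathcal L^{-1}g\|_w\le\Big(\sum_{k\in\mathbb Z}\eta(k)w(|k|)\Big)\|g\|_w. \tag{12}$$

**Step 5: holomorphy.** Fix $\lambda_*\in[0,1]$, with solution $x_*$ and linearization $\mathcal L_*$. For $u=x_0-x_*$, equation (11) becomes
$$u=-\mathcal L_*^{-1}\mathcal K\big[F_\lambda(x_*+u)-F_{\lambda_*}(x_*)-F'_{\lambda_*}(x_*)u\big].$$
For each $\sigma$, choose $R$ so large that $\|x_*\|_w$ and the constant in (12) are bounded independently of $\sigma$. The right side is then a contraction on a small ball, for $\lambda$ in a complex disc about $\lambda_*$ that does not depend on $\sigma$.

The Picard iterates are polynomials in $\lambda$ and are self-adjoint for real $\lambda$. Their limit is thus holomorphic in every norm, and agrees on $[0,1]$ with the solution of Step 3. On a smaller disc, again independent of $\sigma$, a Neumann series inverts $\mathcal L$ holomorphically.

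Finitely many such discs cover $[0,1]$, and the solutions agree on overlaps. Let $\Omega$ be their union. All the $y_j$ now exist and are holomorphic on $\Omega$.

**Step 6: stability.** Proposition 3 gives $\|S\|_{L^p}=O(N^{-K})$, uniformly for $\lambda\in[0,1]$. Convexity in (6) and stationarity give
$$|\delta(0)|_2\le\int_0^\infty e^{-cu}|S(-u)|_2\,du,$$
with the Euclidean norm on tuples. This is the bound required in §3.2. ∎

## 5. Proof of Theorem C for the field theory

All constants in this section are independent of $\varepsilon$ and $L$. The counterterm destroys convexity, so stability needs a different argument.

### 5.1 Renormalized symbols

Expand $(Z+Y)^3$ by (2). The diagrams that pair two of the factors $Z$ sum to $2\gamma(Z+Y)+\gamma\operatorname{tr}(Z+Y)$. Hence $F(Z+Y)/\lambda$ is exactly the sum of the remaining diagrams, which we call *admissible*.

For a kernel, put $\|a\|_{(\alpha)}=\|\omega^\alpha a\|$. For a symbol, put $\|a\|_{w,\alpha}=\|\omega^\alpha a\|_w$. By the spectral theorem, $\|\mathcal Ka\|_{(\alpha+2)}\le\|a\|_{(\alpha)}$.

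**Lemma 5.** Consider an admissible diagram with $m$ factors $z$ and $3-m$ other kernels $a_i$. Its output has $\|\cdot\|_{(-1/4)}$-norm at most $C\prod\|a_i\|_{(1)}$, where $C$ is absolute.

*Proof.* As a function of momentum, $\omega$ is even and subadditive, and $\omega(k)\asymp1+|k|$ on the Brillouin zone. With respect to the measure $L^{-2}\sum_k$, the spectral density of $z$ is $\omega^{-2}$. This function is uniformly bounded in $L^a$ for each $a>1$. The inequalities of Hölder and Young give, for $1\le m\le3$,
$$\|z^{\otimes m}\|_{(-1/8)}^2\le\|\omega^{-1/4}\|_{9}\,\|(\omega^{-2})^{*m}\|_{9/8}\le C. \tag{13}$$

Regard $u=z^{\otimes m}$ as one factor, with $u=1$ if $m=0$. By admissibility it is not paired with itself, so (3) applies to $u$ and the $a_i$. Contraction commutes with translations and therefore conserves momentum. If $k$ is the output momentum, then $\omega(k_u)\le4\omega(k)\prod\omega(k_i)$.

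Let $\Pi_j$ project onto $2^j\le\omega<2^{j+1}$. The contribution of $\Pi_ju$ and the $\Pi_{j_i}a_i$ is at most
$$C2^{-j/4}\|\Pi_ju\|\prod_i2^{j_i/4}\|\Pi_{j_i}a_i\|.$$
Sum over $j,j_i\ge0$, using (13). ∎

Combine Lemma 5 with (4) and $w(1)\le6$. On the unit ball of $\|\cdot\|_{w,1}$, the map $y_0\mapsto-\mathcal Kf_0$ is bounded by $C|\lambda|$ and has Lipschitz constant at most $C|\lambda|$. Here $C$ is *independent of the weight*. Its linearization obeys the same bound on symbols with traces.

For $|\lambda|<2\lambda_0$, with $\lambda_0$ small, Picard iteration from $0$ therefore gives a holomorphic $y_0\in\mathcal A$. It is self-adjoint for real $\lambda$, and $\|y_0\|_{w,1}\le1$ for all $w$. A Neumann series inverts $\mathcal L$. By Lemmas 1 and 5, every $y_j$ is holomorphic and bounded in every norm $\|\cdot\|_{w,1}$, uniformly in the lattice.

The operators $\omega^{-2}$ and $\nabla\omega^{-2}$ commute with $I$ and are bounded from $\|\cdot\|_{(-1/4)}$ to $\|\cdot\|$. Apply them to $S$ and repeat the proof of Proposition 3, with Lemma 5 in place of (3). At each point and for every fixed $p$, this gives
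$$\|\omega^{-2}S\|_{L^p}+\|\nabla\omega^{-2}S\|_{L^p}=O(N^{-K}). \tag{14}$$

### 5.2 Bounds on the background field

Extend all fields periodically. Let $\rho(x)$ be proportional to $e^{-(|x_1|+|x_2|)/10}$, with $\int\rho=1$ on $\varepsilon\mathbb Z^2$. For a field with values in a normed space, write $\|\cdot\|_a$ for its $L^a(\rho)$ norm, and put $\|\psi\|_{1,a}=\|\psi\|_a+\|\nabla\psi\|_a$. Define
$$[A]_q=\|e^{\Delta}A\|_q+\int_0^1u^{-3/4}\|e^{u\Delta}A\|_q\,du.$$

**Lemma 6.** Let $A$ and $\psi$ be periodic fields with values in dual normed spaces. For $q\ge8$ and $q'=q/(q-1)$,
$$\Big|\int\rho\,\langle A,\psi\rangle\Big|\le C[A]_q\min\Big\{\|\psi\|_{1,q'},\ \|\psi\|_{1,1}^{1-4/q}\|\psi\|_{4/3}^{4/q}\Big\},$$
with $C$ independent of $q$.

*Proof.* Since $A=e^{2\Delta}A-2\int_0^1\Delta e^{2u\Delta}A\,du$, the integral equals
$$\int\langle e^\Delta A,e^\Delta(\rho\psi)\rangle-2\int_0^1\!\!\int\langle e^{u\Delta}A,\Delta e^{u\Delta}(\rho\psi)\rangle\,du.$$
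We use the standard lattice heat kernel bounds. For $u\le1$ and $j\le2$, the kernel of $\nabla^je^{u\Delta}$ has $L^1$ norm $O(u^{-j/2})$, also with the weight $e^{|x|}$. Together with $|\nabla\rho|\le C\rho$, they give, uniformly in $a\ge1$,
$$\|\rho^{-1}\Delta e^{u\Delta}(\rho\psi)\|_a\le C\min\{u^{-1/2}\|\psi\|_{1,a},\ u^{-1}\|\psi\|_a\}.$$
Likewise $\|\rho^{-1}e^\Delta(\rho\psi)\|_a\le C\|\psi\|_a$.

Hölder's inequality with $a=q'$ proves the first bound. For the second, use $\|\cdot\|_{q'}\le\|\cdot\|_1^{1-4/q}\|\cdot\|_{4/3}^{4/q}$. This produces the factor $u^{-1/2-2/q}\le u^{-3/4}$. ∎

Define a field of operators on $(M_N,|\cdot|_2)$ by
$$\mathbb A\xi=(Z^2-\gamma)\xi+\xi(Z^2-\gamma)+Z\xi Z-\gamma\operatorname{tr}\xi.$$
From now on $N$ is large, $q=(\log N)^2$ and $p=2\lceil(\log N)^3\rceil$. Using operator norms pointwise, put
$$\Xi=1+[Z]_q+[\mathbb A]_q+\|Y\|_{1,q}.$$

**Lemma 7.** For $N\ge N_0(K)$ we have $(\mathbb E\,\Xi^p)^{1/p}\le C_1$, where $C_1$ is absolute.

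*Proof.* By Minkowski's and Jensen's inequalities and by stationarity, it suffices to work at one point. We show that the operator norms of $Y$ and $\nabla Y$ are $O(1)$ in $L^p(\mathbb P)$, and that those of $e^{u\Delta}Z$ and $e^{u\Delta}\mathbb A$ are $O(u^{-1/16})$. Since $N^{2/p}\le2$, normalized Schatten $p$-norms control these operator norms.

Lemma 4 bounds the contribution of $y_0$ to $Y$ and $\nabla Y$. By Proposition 3, the other $y_j$ contribute at most $C_Kp^{C_K}/N$, which tends to zero.

By (13), $\|e^{u\Delta}z^{\otimes m}\|\le Cu^{-1/16}$. So Lemma 4 also handles $Z$ and $Z^2-\gamma=I(z\otimes z)$.

For the remaining part of $\mathbb A$ we use decoupling and a moment comparison, in the manner of Pisier [25]. Diagonalize the real symmetric kernel $f=e^{u\Delta}(z\otimes z)=\sum\nu_ih_i\otimes h_i$. The operator to be bounded is
$$\sum_i\nu_i\big(G_i\otimes G_i^{\mathsf T}-\mathbb E\,G_i\otimes G_i^{\mathsf T}\big),$$
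where the $G_i=W(h_i)$ are independent GUE matrices.

By Jensen's inequality we may replace the expectation by an independent copy, built from matrices $G_i'$. Set $G_i^\pm=(G_i\pm G_i')/\sqrt2$. The resulting difference is a sum of two operators, each distributed as $T=\sum\nu_iG_i^+\otimes(G_i^-)^{\mathsf T}$.

Wick's theorem writes $\mathbb E(\operatorname{tr}\otimes\operatorname{tr})T^p$ as a sum over two pairings $\pi,\pi'$, with weights $N^{-e(\pi)-e(\pi')}$. A cycle of $\pi\cup\pi'$ of length $2j$ contributes the factor $\sum\nu_i^{2j}\le\|f\|^{2j}$. Therefore
$$\mathbb E(\operatorname{tr}\otimes\operatorname{tr})T^p\le\|f\|^p(\mathbb E\operatorname{tr}G^p)^2\le(36\|f\|)^p,$$
by Lemma 4. ∎

### 5.3 Global stability

The case $\lambda=0$ is trivial, so let $0<\lambda\le\lambda_0\le1$. Put
$$Q=\int\rho|\delta|_2^2,\qquad D=\int\rho\big(|\delta|_2^2+|\nabla\delta|_2^2\big),\qquad Q_4=\int\rho|\delta|_4^4,\qquad E=D+\lambda Q_4.$$
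Direct expansion gives
$$\begin{aligned}\lambda^{-1}\operatorname{tr}\delta\big(F(X)-F(X-\delta)\big)={}&\operatorname{tr}\delta\big((Y+\delta)^3-Y^3\big)+3\operatorname{tr}Z\delta^3\\&+\operatorname{tr}(\delta\,\mathbb A\delta)+2\operatorname{tr}Z(Y\delta^2+\delta Y\delta+\delta^2Y).\end{aligned} \tag{15}$$
The coefficients of this polynomial in $\delta$ involve only $Z$ and $Y$. We therefore need no a priori operator-norm bound on $X$.

With $M=Y+\delta/2$, the first term on the right is
$$\tfrac14\operatorname{tr}\delta^4+2\operatorname{tr}M^2\delta^2+\operatorname{tr}M\delta M\delta\ \ge\ \tfrac14|\delta|_4^4.$$
We estimate the other terms with Lemma 6. We use the discrete Leibniz rule, and the fact that one-step shifts are uniformly bounded on $L^a(\rho)$.

*The cubic term.* Measure $\psi=\delta^3$ pointwise by $|\cdot|_1$. Hölder's inequality gives
$$\|\psi\|_{1,1}\le CQ_4^{1/2}D^{1/2}\le C\lambda^{-1/2}E,\qquad\|\psi\|_{4/3}\le(E/\lambda)^{3/4}.$$
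The second bound of Lemma 6 yields
$$\lambda\Big|\int\rho\operatorname{tr}Z\delta^3\Big|\le C\lambda^{1/4}\,\Xi\,E^{1-1/q}.$$

*The quadratic terms.* Pair $\mathbb A$ with $\psi=\delta\otimes\delta$, whose dual norm is $|\delta|_2^2$. Pair $Z$ with $\psi=Y\delta^2+\delta Y\delta+\delta^2Y$, measured by $|\cdot|_1$. Put $1/a=1/2-2/q$. In both cases,
$$\|\psi\|_{1,q'}\le C\,\Xi\,D^{1/2}\big\||\delta|_2\big\|_a\le C\,\Xi\,D^{1/2}Q^{1/2-4/q}Q_4^{2/q}\le C\,\Xi\,\lambda^{-2/q}E^{1-2/q}.$$
By the first bound of Lemma 6, these terms contribute at most $C\lambda^{1/4}\Xi^2E^{1-2/q}$ after multiplication by $\lambda$.

*The energy inequality.* At neighbouring sites $\rho$ changes by a factor of at most $e^{\varepsilon/10}$. Summation by parts therefore gives $\int\rho\operatorname{tr}\delta\,\omega^2\delta\ge D/2$. It also gives
$$\Big|\int\rho\operatorname{tr}\delta S\Big|\le C(D\Sigma)^{1/2},\qquad\Sigma=\int\rho\big(|\omega^{-2}S|_2^2+|\nabla\omega^{-2}S|_2^2\big).$$
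Testing (6) against $\rho\delta$ and using (15), we obtain
$$\tfrac12\dot Q+\tfrac14E\le C_2\lambda^{1/4}\Xi^2\big(E^{1-1/q}+E^{1-2/q}\big)+C(E\Sigma)^{1/2},$$
where $C_2$ is absolute.

For $b\ge0$ and $k\ge1$ we have $bE^{1-1/k}\le E/24+(24b)^k$. Apply this with $k=q$, $q/2$ and $2$. Since $Q\le E$,
$$\dot Q+\tfrac14Q\le C\Sigma+2\zeta^q+2\zeta^{q/2},\qquad\zeta=24C_2\lambda^{1/4}\Xi^2. \tag{16}$$

Decrease $\lambda_0$ so that $24C_2\lambda_0^{1/4}C_1^2\le e^{-1}$. This choice is independent of $K$.

Fix $m\ge1$. For large $N$ we have $2qm\le p$. Lemma 7 then bounds both $\zeta^q$ and $\zeta^{q/2}$ in $L^m(\mathbb P)$ by $e^{-q/2}$, which is smaller than every power of $1/N$. By (14), $\Sigma$ is $O(N^{-2K})$ in $L^m(\mathbb P)$.

Integrate (16) from $-T$ to $0$, take $L^m(\mathbb P)$ norms, and let $T\to\infty$. By stationarity,
$$(\mathbb E\,Q^m)^{1/m}=O(N^{-2K}),$$
uniformly in $\varepsilon$, $L$ and $\lambda\in[0,\lambda_0]$. Since $|\delta(\varphi)|_2\le C_\varphi Q^{1/2}$, this is the bound required in §3.2.

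Finally, the symbols of $X(\varphi)$ are obtained by smearing $z+y_0,y_1,y_2,\dots$ against $\varphi$. They are bounded uniformly in the lattice. For the $y_j$ this follows from §5.1, and for $z$ it follows from $(1-\Delta)^{-1}\le1$. This completes the proof of Theorem C, and hence of Theorems A and B. ∎
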